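\documentclass[11pt,english]{article}
\usepackage[a4paper]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\newcommand{\Gfun}{\mathcal{G}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eP}{e_{\mathrm{P}}}
\newcommand{\psiP}{\psi_{\mathrm{P}}}
\newcommand{\phiP}{\varphi_{\mathrm{P}}}
\newcommand{\bPsi}{\boldsymbol{\Psi}}
\newcommand{\pp}{\mathsf{p}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}
\def\Re{\mathrm{Re}\,}
\def\Im{\mathrm{Im}\,}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\title{Persistence of motion for the strongly coupled polaron over exponentially long times}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
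\maketitle

\begin{abstract}
The conservation laws allow a moving polaron to slow down by Cherenkov radiation as soon as its kinetic energy exceeds the energy of one phonon. We prove that in the Fr\"ohlich model at strong coupling $\alpha$, without cutoffs, this takes at least a stretched exponentially long time. For every initial state with energy at most $\eps$ above the Pekar energy, where $\alpha^{-2}\leq\eps\leq\alpha^{-\delta}$ and $\delta>0$ is arbitrary, the velocity of the polaron is conserved to leading order up to times $\alpha^2\exp(\eps^{-\gamma})$, with $\gamma>0$ a universal constant. In particular, a Pekar product state travels with the velocity predicted by Landau and Pekar for longer than any power of $\alpha$.
\end{abstract}

\section{Introduction and Main Results}
\label{section1}

The Fr\"ohlich model \cite{frohlich} describes an electron coupled to the optical phonons of an ionic crystal. At strong coupling the electron is bound to a large cloud of phonons, and Landau and Pekar \cite{landau} argued that this polaron travels through the crystal like a heavy free particle. The conservation laws do not support this picture. The energy of a phonon does not depend on its momentum, so a moving polaron can hand all of its momentum to the field at the price of a single phonon. We are interested in how long the motion nevertheless persists.

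In strong coupling units, the Fr\"ohlich Hamiltonian is the self-adjoint operator on $L^2(\R^3)\otimes\mathfrak{F}$ defined by the quadratic form
\begin{equation}\label{eq:H}
H=p^2+\N+\phi(G_x),\qquad G_x(k)=|k|^{-1}e^{-ik\cdot x}.
\end{equation}
Here $x$ and $p=-i\nabla_x$ are the position and momentum of the electron, $\mathfrak{F}$ is the bosonic Fock space over $L^2(\R^3)$, $\N=\int dk\,a_k^*a_k$, $\phi(f)=a(f)+a^*(f)$, and $[a_k,a_{k'}^*]=\alpha^{-2}\delta(k-k')$. We identify one-phonon functions with their Fourier transforms; in position space, $G_x(y)$ is a multiple of $|x-y|^{-2}$. The total momentum $P=p+\alpha^2\int dk\,k\,a_k^*a_k$ commutes with $H$.

Let $W(\alpha^2\varphi)\Omega$ be the coherent state on which $a_k$ acts as $\varphi(k)$. The energy of the Pekar product state $\psi\otimes W(\alpha^2\varphi)\Omega$, with $\|\psi\|_2=1$, is
\begin{equation}
\Gfun(\psi,\varphi)=\langle\psi,h_\varphi\psi\rangle+\|\varphi\|_2^2,\qquad h_\varphi=p^2+V_\varphi,\qquad V_\varphi(x)=2\,\Re\langle G_x,\varphi\rangle .
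\end{equation}
This functional generates the Landau--Pekar equations
\begin{equation}\label{eq:LP}
i\partial_t\psi_t=h_{\varphi_t}\psi_t,\qquad i\alpha^2\partial_t\varphi_t=\varphi_t+\int dx\,|\psi_t(x)|^2G_x .
\end{equation}
By \cite{L}, its minimum $\eP$ is attained at a pair $(\psiP,\phiP)$ of real radial functions, unique up to translations and a phase. We write $f^z=f(\,\cdot-z)$, and denote the Landau--Pekar mass by
\begin{equation}
M=m\alpha^4,\qquad m=\tfrac23\|\nabla\phiP\|_2^2 .
\end{equation}

We consider arbitrary states in the range of the spectral projection $\Pi=\one(H\leq\eP+\eps)$. A particle of mass $M$ and kinetic energy $\eps$ has a speed of order
\begin{equation}
u=\alpha^{-2}\eps^{1/2}.
\end{equation}
The total momentum is unbounded on the range of $\Pi$ and does not determine the motion. Its role is taken by the momentum of the soft phonons and the associated velocity,
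\begin{equation}\label{def:Q}
Q=\alpha^2\int_{|k|\leq\eps^{-1/3}}dk\,k\,a_k^*a_k,\qquad v=Q/M .
\end{equation}
Our main result says that $v$ is the velocity of the polaron, and that it is almost conserved for an exponentially long time. We write $A(t)=e^{iHt}Ae^{-iHt}$.

\begin{theorem}\label{thm:main}
Let $\gamma=10^{-3}$. For any $0<\delta<2$ there exists $\alpha_\delta>0$ such that, if $\alpha\geq\alpha_\delta$ and $\alpha^{-2}\leq\eps\leq\alpha^{-\delta}$, then
\begin{align}
\|(v(t)-v)\,\Pi\|&\leq\eps^\gamma u,\label{eq:main1}\\
\|(x(t)-x-tv)\,\Pi\|&\leq\eps^\gamma u|t|+\eps^{-1/30}\label{eq:main2}
\end{align}
for all $|t|\leq\alpha^2\exp(\eps^{-\gamma})$.
\end{theorem}

The proof is given in Section~\ref{section3}. The bounds hold in operator norm, so the only assumption on the initial state concerns its energy. The polaron may vibrate, and there may be free phonons of arbitrarily large momentum in its way. The time interval always includes $|t|\leq\exp(\alpha^{\gamma\delta})$. We now explain how the Theorem relates to two lines of earlier work.

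\paragraph{Effective dynamics.} The derivation of \eqref{eq:LP} from \eqref{eq:H} was developed in \cite{FS,FG,G,LRSS,Mi} and reached times of order $\alpha^2$ in \cite{LMRSS}. Feliciangeli, Rademacher and Seiringer \cite{FRS} showed that $h_{\varphi_t}$ keeps a spectral gap forever if the energy is close to $\eP$. For such data they obtained a norm approximation with error $C\alpha^{-1}e^{C|t|/\alpha^2}$, which is small up to a multiple of $\alpha^2\log\alpha$. In the energy range of Theorem~\ref{thm:main}, the polaron covers only a vanishing fraction of its own diameter during that time. The following Corollary tracks it over exponentially long distances.

\begin{corollary}\label{cor:pekar}
Let $\delta>0$, and let $\eps=\eps(\alpha)\leq\alpha^{-\delta}$ satisfy $\alpha^2\eps\to\infty$. Let $(\psi_0,\varphi_0)\in H^1(\R^3)\times L^2(\R^3)$ depend on $\alpha$, with $\|\psi_0\|_2=1$ and $\Gfun(\psi_0,\varphi_0)\leq\eP+\eps$. Let $z$ minimize $\|\varphi_0-\phiP^z\|_2$, and set
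\begin{equation}\label{def:V}
V=-\frac{2}{m\alpha^2}\,\langle\nabla\phiP^z,\Im\varphi_0\rangle .
\end{equation}
Then, for every $\eta>0$ and uniformly in $|t|\leq\alpha^2\exp(\eps^{-\gamma/2})$,
\begin{equation}
\lim_{\alpha\to\infty}\big\|\one\big(|x-z-Vt|\geq\eta u|t|+\eps^{-1/20}\big)\,e^{-iHt}\,\psi_0\otimes W(\alpha^2\varphi_0)\Omega\big\|=0 .
\end{equation}
\end{corollary}

To leading order, $V$ is the initial velocity of the solution of \eqref{eq:LP} as defined in \cite{FRS2}. An example is the moving polaron of Landau and Pekar, $\psi_0=\psiP$ and $\varphi_0=\phiP-i\alpha^2V\cdot\nabla\phiP$, whose energy is $\eP+M|V|^2/2$.

\paragraph{Cherenkov radiation.} The lowest energy $E(P)$ at total momentum $P$ satisfies
\begin{equation}
E(P)-E(0)=\min\{|P|^2/2M,\ \alpha^{-2}\}+o(\alpha^{-2})
\end{equation}
by \cite{MMS,BS1,BS2}, and the curvature at $P=0$ also gives the mass $M$ asymptotically \cite{BS2,B}. The essential spectrum at fixed $P$ starts at $E(0)+\alpha^{-2}$ \cite{LMM}, and there is no ground state for large $|P|$ \cite{S}. The ground state band therefore accounts only for speeds of order $\alpha^{-3}$. Results on the motion of dressed particles such as \cite{TS,BCFFS} concern states on such a band. A polaron of speed $|V|\gg\alpha^{-3}$ lies deep in the essential spectrum, and can emit phonons with $k\cdot V\approx\alpha^{-2}$. For the same reason, it was conjectured in \cite{FRS2} that \eqref{eq:LP} has no traveling waves. Theorem~\ref{thm:main} shows that this radiation is ineffective for exponentially long times, at all speeds up to $\alpha^{-2-\delta/2}$.

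We do not prove that the polaron eventually slows down, and we do not approximate the state in norm. The value of $\gamma$ has not been optimized; the golden rule suggests a lifetime of order $\alpha^2\exp(c\eps^{-1/2})$ in the example above. Energies $\eps$ independent of $\alpha$ are not covered. For these one expects friction to act on the time scale $\alpha^2$.

\paragraph{Method of proof.} The force exerted by phonons of large momentum, which we call hard, need not be exponentially small. We show instead that it cannot accumulate. Phonons do not propagate, so a moving polaron interacts with the hard phonons in a given slab of space only while it passes through. During this passage it transfers a momentum much smaller than $\eps^{-1/2}$ to them, up to an exponentially small error. A slab that contains no hard phonons at the beginning and at the end receives no hard momentum at all. By energy conservation only about $\alpha^2\eps$ slabs are occupied, however many have been crossed. The total loss is thus much smaller than the momentum $\alpha^2\eps^{1/2}$ of the polaron.

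The static input is a quantum version of the quadratic lower bounds of \cite{FRS}, which rest on \cite{Le}. Its proof uses ideas from \cite{LT,FSe}. We define the position of the polaron by projecting the field onto the Pekar minimizers, as in \cite{FRS2}; related position operators appear in \cite{BS1,BS2,B}. We also use exponential weights \cite{CT} and propagation observables \cite{SS}.

\section{Properties of Low-Energy States and of Hard Phonons}
\label{section2}

From now on $\delta$ is fixed and $\alpha$ is large. The positive constants $C$ and $c$ may depend on $\delta$ and may change from line to line. We set $\hbar=\alpha^{-2}$ and
\begin{equation}\label{def:par}
L=\eps^{-1/240},\qquad K=\eps^{-1/3}=L^{80},\qquad T=L^9/u,\qquad \bar n=L^5\eps/\hbar,\qquad \pp=\eps^{1/2}/\hbar .
\end{equation}
Then $\hbar\leq\eps$ and
\begin{equation}\label{eq:par}
\hbar T=L^9K^{3/2},\qquad K\bar n=L^{-35}\pp,\qquad \pp/M=u/m .
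\end{equation}
A number, vector or operator is called \emph{negligible} if its norm is at most $Ce^{-cL^{1/2}}$, and $\approx$ denotes equality up to a negligible term. Since $L\geq\alpha^{\delta/240}$, a negligible term remains so when multiplied by $\alpha^C$ or by $e^{CL^{1/3}}$.

\subsection{Preliminary Lemmas}

Let $\langle p\rangle=(1+p^2)^{1/2}$ and $\|\Psi\|_+^2=\langle\Psi,(1+p^2+\N)\Psi\rangle$. We recall the commutator bound of \cite{LY} and the bounds of \cite[Lemma~10]{FS}.

\begin{lemma}\label{lemma:form}
Let $w_x(k)=w(k)e^{-ik\cdot x}$. Then
\begin{equation}\label{eq:LY}
|\langle\Phi,a(w_x)\Psi\rangle|\leq\big\||k|^{-1}w\big\|_2\big(\|p\Phi\|\|\N^{1/2}\Psi\|+\|(\N+\hbar)^{1/2}\Phi\|\|p\Psi\|\big).
\end{equation}
If $|w(k)|\leq C|k|^{-1}$, then $\pm\phi(w_x)\leq\eta(p^2+\N)+C_\eta$ for every $\eta>0$, and
\begin{equation}\label{eq:FS}
\|a(w_x)\Psi\|\leq C\|\langle p\rangle\N^{1/2}\Psi\|,\qquad \|\langle p\rangle^{-1}a^*(w_x)\Psi\|\leq C\|(\N+\hbar)^{1/2}\Psi\| .
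\end{equation}
\end{lemma}

By a \emph{cutoff} we mean a real function $g$ supported in $[-C,C]$ with $\|g^{(n)}\|_\infty\leq C^{n+1}n!^2$ for all $n$. Its Fourier transform is bounded by $Ce^{-c|s|^{1/2}}$. Our estimates depend on a cutoff only through these constants.

\begin{lemma}\label{lemma:CT}
Let $\mathsf B\geq E>0$ and $A$ be self-adjoint. Assume that $e^{i\theta A}$, $\theta\in\R$, preserves the form domain of $\mathsf B$, and that the forms $\mathsf B_\theta=e^{i\theta A}\mathsf Be^{-i\theta A}$ extend analytically to $|\theta|\leq1$, with $\|\mathsf B^{-1/2}(\mathsf B_\theta-\mathsf B)\mathsf B^{-1/2}\|\leq\frac12$. Let $g$ be a cutoff and $\mathcal R=E\mathsf B^{-1}$.
\begin{itemize}
\item[(a)] If $\mathcal O=g(\mathsf B/E)$, or $\mathcal O=\mathcal Re^{is\mathcal R}$ with $|s|\leq L/4$, then $\one(\pm A\geq r+L)\,\mathcal O\,\one(\pm A\leq r)\approx0$ uniformly in $r\in\R$. Moreover, $\|[A,g(\mathsf B/E)]\|\leq C$.
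\item[(b)] If $\|\one(A\geq r)g_1(\mathsf B/E)\|\leq\frac12$ for a cutoff $g_1$ with $g_1g=g$, then $\one(A\geq r+L^2)g(\mathsf B/E)\approx0$.
\end{itemize}
\end{lemma}

\begin{proof}
The operator $e^{i\theta A}\mathcal Re^{-i\theta A}$ extends analytically to $|\theta|\leq1$ with norm at most $2$. Hence $\|e^{\pm A}e^{is\mathcal R}e^{\mp A}\|\leq e^{2|s|}$ and $\|[A,\mathcal R]\|\leq2$. On $(0,1]$ the function $g(1/\,\cdot\,)$ agrees with a cutoff, so
\begin{equation}\label{eq:gR}
g(\mathsf B/E)=\int ds\,\check g(s)e^{is\mathcal R},\qquad|\check g(s)|\leq Ce^{-c|s|^{1/2}} .
\end{equation}
The part $|s|>L/4$ is negligible, and (a) follows. For $r'\geq r$, write $g=g_1g$ and apply (a) to $g_1$. This gives $\|\one(A\geq r'+L)g\|\leq\frac12\|\one(A\geq r')g\|$ up to a negligible term. Iterating $\lfloor L\rfloor$ times proves (b).
\end{proof}

We shall need energy bounds that survive multiplication by a weight. If $\Psi=g(\mathsf B/E)\Phi$ with $g$ supported in $[-C,C]$, we define the \emph{lift} of $\Psi$ as the square-summable sequence $\bPsi=((\mathsf B/2CE)^j\Psi)_{j\geq0}$. Operators act on it componentwise. Shifting the index gives
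\begin{equation}\label{eq:lift}
\|F\mathsf B\bPsi\|\leq2CE\,\|F\bPsi\|\qquad\text{for every bounded operator }F .
\end{equation}
The $j$-th component equals $(2/3)^jg_j(\mathsf B/E)\Phi$, where the $g_j$ are cutoffs with uniform constants. Hence every estimate that holds for all cutoffs also holds for the lift.

\subsection{Position and velocity of the polaron}

In this subsection we identify $\mathfrak F$ with the $L^2$-space of a Gaussian measure, in which $\frac12\phi(f)$ acts as multiplication by $\langle q,f\rangle$ for real $f$. Then $a\Psi=\frac\hbar2\nabla_q\Psi$ takes values in $L^2(\R^3)$, and $\langle\Psi,\N\Psi\rangle=\|a\Psi\|^2$. For a real bounded function $j(x,q)$ that is Lipschitz in $x$ and along $L^2$-directions in $q$, we have the IMS formula
\begin{equation}\label{eq:IMS}
\langle j\Psi,Hj\Psi\rangle=\Re\langle j^2\Psi,H\Psi\rangle+\big\||\nabla j|\Psi\big\|^2,\qquad|\nabla j|^2=|\nabla_xj|^2+\tfrac{\hbar^2}4\|\nabla_qj\|_2^2 .
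\end{equation}

The function $\psiP$ is smooth and decays exponentially together with its derivatives, by \cite{L} and elliptic regularity. Hence $\phiP=-\int dx\,\psiP(x)^2G_x$ lies in all Sobolev spaces, and $\phiP$ and its derivatives are $O(|y|^{-2})$.

Let $\Gamma=\one(|k|\leq L^6)$, so that $\tilde q=\Gamma q$ is almost surely a smooth function. We measure the distance of a configuration from a polaron by
\begin{equation}
d(x,q)=\inf_{z\in\R^3}\max\big\{L^{-5}|x-z|,\ L\|\tilde q-\phiP^z\|_{L^2(|y-z|\leq L^6)}\big\}.
\end{equation}
Note that $|\nabla_xd|\leq L^{-5}$ and $\|\nabla_qd\|_2\leq L$.

Let $\varphi_L$ be a smooth radial truncation of $\phiP$ to $|y|\leq L^5$, with $\|\varphi_L-\phiP\|_{H^3}\leq CL^{-5/2}$. Suppose that $d<2$, and let $z_0$ attain the infimum. On the ball $|z-x|\leq3L^5$, the function $z\mapsto\langle\tilde q,\varphi_L^z\rangle$ is within $C/L$ in $C^3$ of $z\mapsto\langle\phiP^{z_0},\phiP^z\rangle$. The latter vanishes at infinity and has a unique maximum at $z_0$, with Hessian $-m/2$. Hence the former has a unique maximizer $X_0(x,q)$ on this ball. It satisfies $|X_0-z_0|\leq C/L$ and is locally independent of $x$.

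Fix a smooth $0\leq\vartheta\leq1$ with $\vartheta=1$ on $(-\infty,1]$ and $\vartheta=0$ on $[3/2,\infty)$. The position of the polaron is
\begin{equation}
X=x+\vartheta(d)(X_0-x).
\end{equation}
It satisfies
\begin{equation}\label{eq:Xglobal}
|X-x|\leq3L^5,\qquad|\nabla_xX|\leq C\,\one(d>1),\qquad\|\nabla_qX\|_2\leq CL^6 .
\end{equation}
Differentiating the equation $\langle\tilde q,\nabla\varphi_L^{X}\rangle=0$ gives
\begin{equation}\label{eq:gradX}
\big\|\nabla_qX_i+\tfrac2m\partial_i\phiP^X\big\|_2\leq C/L\qquad\text{on }\{d\leq1\}.
\end{equation}

The following Lemma is proved in the Appendix. We write $\N_>=\int_{|k|>L^6}dk\,a_k^*a_k$.

\begin{lemma}[Quadratic Bounds for $H$]\label{lemma:coercive}
There is $C_0>1$ such that $H\geq\eP-(C_0-1)\hbar$. The operator
\begin{equation}
B=H-\eP+C_0\eps\geq\eps
\end{equation}
has the following properties. For all $\Psi$ in its form domain, with $\one_*=\one(d>1/4)$,
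\begin{equation}\label{eq:coer1}
\begin{aligned}
\|\one_*\Psi\|^2+\|\one_*p\Psi\|^2+\|\one_*a\Psi\|^2&\leq CL^2\langle\Psi,B\Psi\rangle,\\
\langle\Psi,\N_>\Psi\rangle+|\langle\Psi,a((1-\Gamma)G_x)\Psi\rangle|&\leq CL^2\langle\Psi,B\Psi\rangle .
\end{aligned}
\end{equation}
If $\Psi$ is supported in $\{d\leq1\}$, then
\begin{equation}\label{eq:coer2}
\|(a-\phiP^X)\Psi\|^2\leq C\langle\Psi,B\Psi\rangle .
\end{equation}
\end{lemma}

The quadratic form of $i[H,X_i]$ is
\begin{equation}\label{eq:current}
\dot X_i[\Psi]=2\,\Im\langle(\nabla_xX_i)\Psi,\nabla_x\Psi\rangle+\hbar\,\Im\langle(\nabla_qX_i)\Psi,a\Psi\rangle .
\end{equation}
This is the integral of a current density. Replacing $\Psi$ by $j\Psi$ with real $j$ multiplies the density by $j^2$.

\begin{lemma}\label{lemma:velocity}
If $\Psi$ is supported in $\{d\leq1\}$, then
\begin{equation}
|\dot X[\Psi]|\leq\frac{Cu}\eps\langle\Psi,B\Psi\rangle,\qquad|\dot X[\Psi]-\langle\Psi,v\Psi\rangle|\leq\frac{Cu}{L\eps}\langle\Psi,B\Psi\rangle .
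\end{equation}
\end{lemma}

\begin{proof}
Let $b=a-\phiP^X$. The first term in \eqref{eq:current} vanishes. In the second we may replace $a$ by $b$, since $\phiP$ is real. By \eqref{eq:gradX},
\[
\dot X[\Psi]=-\tfrac{2\hbar}m\,\Im\langle\nabla\phiP^X\,\Psi,b\Psi\rangle+O\big(\hbar L^{-1}\|\Psi\|\|b\Psi\|\big).
\]
We also insert $a=b+\phiP^X$ in $\langle\Psi,v\Psi\rangle=\frac\hbar m\langle a\Psi,k\one(|k|\leq K)a\Psi\rangle$. Since $\phiP$ is smooth and radial, this gives the same expression with the additional error $O(\hbar K\|b\Psi\|^2)$. The claims follow from \eqref{eq:coer2}, $B\geq\eps$, $\hbar\eps^{-1/2}=u/\eps$ and $K\eps^{1/2}\leq1/L$.
\end{proof}

From now on we abbreviate $g(B/\eps)$ by $g$, and write $\one_z=\one(z\leq x_1<z+1)$ for $z\in\R$. We fix a cutoff $g_0$ equal to $1$ on $[0,2]$, so that $g=g_0(B+1)g$.

\begin{lemma}\label{lemma:tails}
Let $\Sigma=\one(\N_>\leq\hbar\bar n)\one(\N\leq C_1)$ with $C_1$ sufficiently large. For every cutoff $g$,
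\begin{equation}\label{eq:tails}
\one(d\geq1/2)\,g\approx0,\qquad(1-\Sigma)\,g\approx0,\qquad\|[X,g]\|+\|[x,g]\|\leq CL^6 .
\end{equation}
Moreover, $\one(|x_1-z|\geq L^8/2)\,\mathcal O\,\one_z\approx0$ for $\mathcal O=g$ and for $\mathcal O=\eps B^{-1}e^{is\eps/B}$, $|s|\leq L/4$.
\end{lemma}

\begin{proof}
For small $c$, Lemma~\ref{lemma:CT} applies to $\mathsf B=B$, $E=\eps$ and each of
\[
A=cL^3\max\{d,1/4\},\qquad A=cL^{-2}\N_>/\hbar,\qquad A=cL^{-6}X_i .
\]
In the first case $|\nabla A|\leq CcL^{-2}\one_*$, and we use the first line of \eqref{eq:coer1}. In the second case we use its second line. In the third case we use \eqref{eq:Xglobal}, \eqref{eq:coer1} and $\hbar\|a\Phi\|\|\Psi\|\leq C\|B^{1/2}\Phi\|\|B^{1/2}\Psi\|$. By Lemma~\ref{lemma:form}, it also applies to $\mathsf B=B+1$, $E=1$ and $A=c\N/\hbar$.

Part (a) gives the statements about $X$ and $x$. By \eqref{eq:coer1} and $\N\leq C(B+1)$, the hypothesis of part (b) holds at the thresholds $d=1/3$, $\N_>=CL^2\eps$ and $\N=C$. This gives the first two statements in \eqref{eq:tails}.
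\end{proof}

\subsection{Hard phonons}

We want to localize in $y_1$ the momentum that phonons carry in the direction $e_2$. We therefore use the mixed representation in which the electron has the variables $(x_1,p_2,p_3)$ and each phonon has the variables $(y_1,k_2,k_3)$.

The interaction connects configurations $\xi,\xi'$ that differ by one phonon $(y_1,k_\perp)$, where $k_\perp=(k_2,k_3)$. Their electron momenta $p_\perp,p_\perp'$ differ by $\pm k_\perp$. The form factor is $(2/\pi)^{1/2}\mathsf K_0(|k_\perp||x_1-y_1|)$, with the modified Bessel function $\mathsf K_0>0$. We write $\phi[\mu]$ for the interaction with its kernel multiplied by $\mu(\xi,\xi')$, and set $\varrho=|k_2||x_1-y_1|$.

Let $\widetilde G(k)=(k_1^2+|k_\perp|^2/9)^{-1/2}\leq3/|k|$. Since $e^{t/2}\mathsf K_0(t)\leq C\mathsf K_0(t/3)$, a bound $|\mu|\leq e^{\varrho/2}f_1(\xi)f_2(\xi')w(y_1,k_2)$ implies
\begin{equation}\label{eq:major}
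|\langle\Phi,\phi[\mu]\Psi\rangle|\leq C\big\langle f_1|\Phi|,\phi(w\widetilde G_x)f_2|\Psi|\big\rangle .
\end{equation}
Absolute values are taken in the mixed representation. They do not increase $\|\cdot\|_+$.

Fix an integer $s=s(\delta)$ with $L^{-s}\leq\hbar/K$, and define
\begin{equation}
\omega(t)=\min\Big\{1,\frac{\max\{|t|,K\}}{LK}\Big\}^s,\qquad\theta(t)=\mathrm{sgn}(t)\,(|t|-LK)_+ .
\end{equation}
Then $\omega(t+t')\leq C(\omega(t)+\omega(t'))$, and $\omega(t)=L^{-s}$ for $|t|\leq K$. For an interval $I\subset\R$ let $\tau_I=\omega(k_2)\one(|k_2|>K)\one(y_1\in I)$. For a $1$-Lipschitz function $0\leq\chi\leq1$, we define a local hard number and a local hard momentum by
\begin{equation}\label{def:LY}
\Lambda(I)=\sum_{\text{phonons}}\tau_I(y_1,k_2)^2,\qquad Y(\chi)=\chi(x_1)\theta(p_2)+\sum_{\text{phonons}}\chi(y_1)\theta(k_2).
\end{equation}
These are multiplication operators. They commute with $P_2$, $Q$ and $\Sigma$, and $\hbar\Lambda(\R)\leq\N_>$. The electron is included in $Y(\chi)$ so that the emission of a phonon of very large momentum changes $Y(\chi)$ only a little.

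Let $H_I$ be the Hamiltonian in which the phonons with $|k_2|>K$ and $y_1\notin I$ are decoupled from the electron. It is the average of $H$ and the conjugate of $H$ by the parity of the number of these phonons. Hence $B_I=H_I-\eP+C_0\eps\geq\eps$. In the rest of this subsection $I$ is fixed, $\tau=\tau_I$ and $\Lambda=\Lambda(I)$. The case $I=\R$, $H_I=H$ is allowed.

\begin{lemma}\label{lemma:vertex}
We have
\begin{equation}\label{eq:vertex}
\big\|\one(|p_2|>K)|p|^{-1}\phi(\tau\widetilde G_x)\Psi\big\|^2\leq C\hbar\big(K^{-3}\|\langle p\rangle\Lambda^{1/2}\Psi\|^2+K^{-1}\|\Psi\|^2\big).
\end{equation}
\end{lemma}

\begin{proof}
We work in momentum space. Let $\tilde a=\tau a$, so that $\int dk\,\tilde a_k^*\tilde a_k=\hbar\Lambda$. All phonon momenta below satisfy $|k|>K$, and
\begin{equation}\label{eq:int}
\sup_p\int_{|k|>K}dk\,\widetilde G(k)^2\langle p-k\rangle^{-2}\leq C/K .
\end{equation}
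By the Cauchy--Schwarz inequality, $\|a(\tau\widetilde G_x)\Psi\|^2\leq C\hbar K^{-1}\|\langle p\rangle\Lambda^{1/2}\Psi\|^2$. The prefactor in \eqref{eq:vertex} contributes another $K^{-2}$.

For the creation operator, normal ordering and $\tau\leq1$ give
\begin{multline*}
\|(a^*(\tau\widetilde G_x)\Psi)(p)\|^2\leq\hbar\int dk\,\widetilde G(k)^2\|\Psi(p+k)\|^2\\
+\int dk\,dk'\,\widetilde G(k)\widetilde G(k')\|\tilde a_{k'}\Psi(p+k)\|\|\tilde a_k\Psi(p+k')\| .
\end{multline*}
We multiply by $\one(|p_2|>K)|p|^{-2}$ and integrate over $p$. By \eqref{eq:int}, the first term gives at most $C\hbar K^{-1}\|\Psi\|^2$. By symmetry in $k,k'$, the second gives at most
\[
K^{-2}\int dp\,dk\,dk'\,\widetilde G(k)^2\frac{\langle p+k\rangle^2}{\langle p+k'\rangle^2}\|\tilde a_{k'}\Psi(p+k)\|^2 .
\]
Integrating over $k$ at fixed $p+k$ and using \eqref{eq:int} completes the proof.
\end{proof}

We call a bounded function $f>0$ of the configuration a \emph{weight} if $|\partial_{x_1}f|\leq\frac14|p_2|f$, and $f(\xi)\leq Ce^{\varrho/8}f(\xi')$ whenever the interaction connects $\xi$ and $\xi'$. The next Lemma says that the electron has little kinetic energy at large momenta, unless many hard phonons are present.

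\begin{lemma}\label{lemma:elliptic}
Let $\bPsi$ be the lift of a vector $g_0(B_I+1)\Phi$, and let $f$ be a weight. Then
\begin{equation}\label{eq:ell1}
\|f\bPsi\|_+\leq C\|f\bPsi\| .
\end{equation}
If $(\Lambda+1)^{1/2}f$ is bounded and $\Theta^2=\hbar K^{-3}\|(\Lambda+1)^{1/2}f\bPsi\|^2+\hbar K^{-1}\|f\bPsi\|^2$, then
\begin{equation}\label{eq:ell2}
\|\omega(p_2)f\bPsi\|_+^2+\big\langle\omega(p_2)f|\bPsi|,\phi(\tau\widetilde G_x)f|\bPsi|\big\rangle\leq C\Theta^2 .
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{eq:lift}, $\Re\langle f^2\bPsi,H_I\bPsi\rangle\leq C\|f\bPsi\|^2$. The free part of the left side equals $\|(p^2+\N)^{1/2}f\bPsi\|^2-\|(\partial_{x_1}f)\bPsi\|^2$. By \eqref{eq:major} and Lemma~\ref{lemma:form}, the interaction is at most $\frac14\|f\bPsi\|_+^2+C\|f\bPsi\|^2$ in absolute value. This proves \eqref{eq:ell1}.

Write $\omega=\omega(p_2)$, and denote the two terms on the left of \eqref{eq:ell2} by $Z^2$ and $Z'$. We repeat the argument with $\omega f$ in place of $f$. For configurations connected by the interaction of $H_I$ we have $\omega(p_2)\leq C(\omega(p_2')+\tau)$. Therefore
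\[
Z^2\leq C\|\omega f\bPsi\|^2+CZ'\leq CK^{-2}Z^2+CL^{-2s}\|f\bPsi\|^2+CZ' .
\]
In $Z'$ we split the left entry at $|p_2|=K$. Lemmas~\ref{lemma:vertex} and~\ref{lemma:form}, together with \eqref{eq:ell1} for the weights $f$ and $(\Lambda+1)^{1/2}f$, give $Z'\leq CZ\Theta+CL^{-s}\|f\bPsi\|^2$. Since $L^{-s}\leq\hbar/K$, the claim follows.
\end{proof}

Applying \eqref{eq:ell1} successively to truncations of $(1+\N)^{j/2}$ shows that
\begin{equation}\label{eq:moments}
\|\N^2g\|\leq C
\end{equation}
for every cutoff $g$.

We can now bound the change of the quantities \eqref{def:LY} during the time $T$. It will suffice to follow momenta modulo $\Xi=\lceil\alpha^4\rceil$, which leaves only polynomially many integer values to distinguish. Let
\begin{equation}
n_0=L^{13}K^{1/2},\qquad\nu(n)=L^{-3}n,\qquad\rho(n)=L^{11}K^{1/2}n .
\end{equation}

\begin{lemma}\label{lemma:passage}
Let $\Lambda_i$ be the hard numbers of at most nine intervals that partition $I$, and let $Y_i$ be at most nine operators of the form $Y(\chi)$. Let $\lambda_i\geq0$, $\eta_i\in\R$ and $n\geq n_0+\sum_i\lambda_i$, and set
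\begin{equation}
A=L\max\Big\{\max_i\frac{|\Lambda_i-\lambda_i|}{\nu(n)},\ \max_i\frac{\dist(Y_i-\eta_i,\Xi\mathbb Z)}{\rho(n)}\Big\}.
\end{equation}
Then, for every cutoff $g$ and all $|t|\leq T$,
\begin{equation}
\one(A\geq L)\,e^{-iH_It}g(B_I/\eps)\,\one(A\leq1)\approx0 .
\end{equation}
\end{lemma}

\begin{proof}
Write $\nu=\nu(n)$ and $\rho=\rho(n)$, and note that $\rho\geq L^{24}K$. When a phonon is emitted or absorbed, $\Lambda_i$ changes by at most $\tau^2$. The change of $Y_i$ is at most
\begin{equation}\label{eq:J}
J=|\theta(p_2)-\theta(p_2')-\theta(p_2-p_2')|+\varrho\,\one(|k_2|>LK).
\end{equation}
The function $\theta$ is odd and $1$-Lipschitz, and $|\theta(t)-t|\leq LK$. The first term in \eqref{eq:J} is therefore at most $3\min\{|p_2|,|p_2'|,|k_2|,LK\}$. It follows that
\begin{equation}\label{eq:jumpA}
|A(\xi)-A(\xi')|\leq\frac L\nu\tau^2+\frac L\rho J\leq L^{-2}(1+\varrho),\qquad|\partial_{x_1}A|\leq\frac L\rho|\theta(p_2)| .
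\end{equation}

We write $g(B_I/\eps)$ as $g_0(B_I+1)$ times the Fourier integral of $g$, and discard the times exceeding $L/\eps\leq T$. It then suffices to treat $e^{-iH_It}g_0(B_I+1)$ for $|t|\leq2T$. Let $\Phi=\one(A\leq1)\Phi$ be normalized, and let $\bPsi$ be the lift of $e^{-iH_It}g_0(B_I+1)\Phi$. Set
\[
F=e^{\min\{A-L,0\}},\qquad f=e^{-|A-L|/2},\qquad\langle F\rangle=\langle\bPsi,F\bPsi\rangle .
\]
By \eqref{eq:jumpA} and \eqref{eq:major}, Lemma~\ref{lemma:CT} applies to $\mathsf B=B_I+1$, $E=1$ and the operator $LA$. So at time zero $\one(A\geq2)\bPsi\approx0$, and $\langle F\rangle$ is negligible. Since $\one(A\geq L)\leq F$, it remains to prove
\begin{equation}\label{eq:gronwall}
|\partial_t\langle F\rangle|\leq CT^{-1}\langle F\rangle .
\end{equation}

The function $f$ is a weight with $f^2\leq F$. Since $\Lambda\leq n(1+A/L)$, we also have $(\Lambda+1)f^2\leq CnF$. Thus Lemma~\ref{lemma:elliptic} applies, with
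\begin{equation}\label{eq:Theta}
\Theta^2\leq C\hbar(nK^{-3}+K^{-1})\langle F\rangle .
\end{equation}
We have $|\partial_{x_1}F|\leq(L/\rho)|\theta(p_2)|f^2$, and $\omega=1$ where $\theta\neq0$. Hence the commutator of $F$ with $p^2$ contributes at most $C(L/\rho)\Theta^2$.

The commutator with the interaction has the multiplier $F(\xi)-F(\xi')$, and
\[
|F(\xi)-F(\xi')|\leq Ce^{\varrho/8}f(\xi)f(\xi')\Big(\frac L\nu\tau^2+\frac L\rho J\Big).
\]
We estimate it by \eqref{eq:major} in three parts.
\begin{itemize}
\item Since $\tau^2\leq C\tau(\omega(p_2)+\omega(p_2'))$, the term $\tau^2$ gives at most $C\Theta^2$ by \eqref{eq:ell2}.
\item Consider $J$ for $|k_2|\geq LK/2$. Here $\tau\geq c$, and one of the electron momenta is at least $LK/4$ in absolute value. By symmetry we may assume it is $p_2$. Then
\[
J\leq Ce^{\varrho/8}\,\one(|p_2|>K)\omega(p_2)\;\tau\,\min\{\langle p_2'\rangle,LK\}.
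\]
We apply Lemma~\ref{lemma:vertex} to $\min\{\langle p_2\rangle,LK\}f|\bPsi|$, bounding the minimum by $LK$ in the first term of \eqref{eq:vertex} and by $\langle p\rangle$ in the second. By Lemma~\ref{lemma:elliptic}, this part is at most $C\Theta L(\hbar nK^{-1}\langle F\rangle)^{1/2}$.
\item Consider $J$ for $|k_2|<LK/2$. Here $J\leq|k_2|$, and $J=0$ unless both electron momenta are at least $LK/2$ in absolute value. So $J\leq C|k_2|\omega(p_2)\omega(p_2')$. Since $\int_{|k_2|<LK}dk\,k_2^2|k|^{-4}=2\pi LK$, the bounds \eqref{eq:LY} and \eqref{eq:ell2} show that this part is at most $C(LK)^{1/2}\Theta^2$.
\end{itemize}
Using \eqref{eq:Theta} and $n\geq K^{1/2}$, we obtain
\[
|\partial_t\langle F\rangle|\leq C\hbar\Big(\frac L\nu\big(nK^{-3}+K^{-1}\big)+\frac L\rho\,\frac{Ln}K\Big)\langle F\rangle=\frac CT\Big(L^{13}K^{-3/2}+\frac{n_0}n+1\Big)\langle F\rangle ,
\]
where the last step is \eqref{eq:par}. This proves \eqref{eq:gronwall}.
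\end{proof}

\section{Proof of the Main Results}
\label{section3}

We write $U_t=e^{-iHt}$ and introduce the momentum scales
\begin{equation}
\kappa_0=L^{-8}\pp,\qquad\kappa=L^{-1/2}\pp .
\end{equation}
We say that an operator $\mathcal O$ \emph{almost conserves} $Q_i$ if
\[
\one(\dist(Q_i,\mathcal J)>\kappa_0)\,\mathcal O\,\one(Q_i\in\mathcal J)\approx0
\]
uniformly over all intervals $\mathcal J$.

The link between $Q_2$ and the total hard momentum $Y=Y(1)$ is the identity
\[
P_2-Y-Q_2=p_2-\theta(p_2)+\sum_{\text{phonons with }|k|>K}\big(k_2-\theta(k_2)\big).
\]
On the range of $\Sigma$, the right side is at most $2LK\bar n=2L^{-34}\pp$ in absolute value, and $|Q|\leq\alpha^3\ll\Xi$. This has the following consequence.
\begin{equation}\label{eq:principle}
\parbox{0.84\textwidth}{If $\mathcal O=\Sigma\mathcal O\Sigma$ commutes with $P_2$ and connects only values of $Y$ that differ by at most $CL^{-9}\pp$ modulo $\Xi$, then $\mathcal O$ almost conserves $Q_2$.}
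\end{equation}

The first three Lemmas concern times up to $T$.

\begin{lemma}\label{lemma:short}
For every cutoff $g$ and $|t|\leq T$, the operator $U_tg$ almost conserves each $Q_i$.
\end{lemma}

\begin{proof}
By rotation invariance it suffices to consider $Q_2$. By Lemma~\ref{lemma:tails}, $U_tg\approx\Sigma U_tg\Sigma$. We decompose the range of $\Sigma$ according to the polynomially many values of $\lfloor\Lambda(\R)\rfloor$ and of $\lfloor Y\rfloor$ modulo $\Xi$. To each piece we apply Lemma~\ref{lemma:passage} with $I=\R$ and $n=n_0+\bar n$, and insert the resulting projection $\one(A<L)$ on the left. Since $\rho(n)\leq2L^{24}K\bar n=2L^{-11}\pp$, the resulting operator satisfies the hypothesis of \eqref{eq:principle}.
\end{proof}

Next we show that a polaron with $|Q|\geq9\kappa$ moves. Given $Q^0\in\R^3$ with $|Q^0|\geq9\kappa$, we choose the coordinate axes so that $Q^0_1=Q^0_2=Q^0_3\geq5\kappa$, and set
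\begin{equation}
S=\prod_{i=1}^3\one(|Q_i-Q^0_i|\leq\kappa).
\end{equation}

\begin{lemma}\label{lemma:motion}
For every cutoff $g$ and $z\in\R$,
\begin{align}
\one(|x_1-z|\geq L^{10})\,U_tg\,\one_z&\approx0\qquad\text{for }|t|\leq T,\label{eq:max}\\
\one(x_1\leq z+L^8)\,U_tgS\,\one_z&\approx0\qquad\text{for }T/2\leq t\leq T.\label{eq:min}
\end{align}
\end{lemma}

\begin{proof}
Complex conjugation in position space commutes with $H$ and $x$, so we may assume $t\geq0$. Let $\Psi$ be normalized, and let $\bPsi$ be the lift of $U_tg\one_z\Psi$ for $\mathsf B=B$, $E=\eps$. For $\sigma=\pm1$ and $w\in\R$ we use the functions
\[
F=\frac1{1+e^r},\qquad f=(-F')^{1/2}=\frac1{2\cosh(r/2)},\qquad\text{evaluated at}\quad r=\sigma(X_1-z)+2L^8-wt .
\]
By Lemma~\ref{lemma:tails}, $\langle\bPsi,F\bPsi\rangle$ is negligible at time zero.

Let $\Phi=\vartheta(d+1/2)f\bPsi$, which is supported in $\{d\leq1\}$. Since $\one(d\geq1/2)\bPsi\approx0$, the formula \eqref{eq:current} gives
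\begin{equation}\label{eq:dF}
\partial_t\langle\bPsi,F\bPsi\rangle=w\|f\bPsi\|^2-\sigma\dot X_1[f\bPsi]\approx w\|\Phi\|^2-\sigma\dot X_1[\Phi].
\end{equation}
On $\{d\leq1\}$ we have $|\nabla f|\leq C\hbar f$. By \eqref{eq:IMS} and \eqref{eq:lift}, $\langle\Phi,B\Phi\rangle\leq C\eps\|\Phi\|^2$ up to a negligible term. Lemma~\ref{lemma:velocity} now shows that \eqref{eq:dF} is bounded above by a negligible term if $w=-Cu$ with $C$ large. Hence $\one(r\leq0)\bPsi\approx0$ for both signs $\sigma$. Since $uT=L^9$, this proves \eqref{eq:max}.

For \eqref{eq:min} we take $\Psi=S\Psi$. By Lemma~\ref{lemma:short}, $\bPsi$ is then supported in $|Q_1-Q_1^0|\leq\kappa+\kappa_0$, up to a negligible term. We claim that multiplication by $f$ does not spoil this.

The unitary $e^{i\xi Q_1}$ acts as a point transformation in $q$, which translates $\tilde q$ along $e_1$. For $|\xi|\leq1$ and on vectors supported in $\{d\leq1/2\}$, we therefore have the Weyl relation
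\[
e^{i\xi Q_1}e^{i\lambda X_1}=e^{i\lambda X_1}e^{i\xi(Q_1+\lambda)},\qquad\lambda\in\R .
\]
Let $\zeta$ be a shifted cutoff on the scale $\kappa$, equal to $1$ within $2\kappa$ of $Q^0_1$ and to $0$ beyond $3\kappa$. In the Fourier integrals for $\zeta(Q_1)$ and $f$, the parts $|\xi|>1$ and $|\lambda|>L$ are negligible. Since $L+\kappa_0\leq\kappa$, the Weyl relation gives $\zeta(Q_1)f\bPsi\approx f\bPsi$. In particular $\one(Q_1<2\kappa)\Phi\approx0$.

The function $\vartheta(d+1/2)f$ is $C$-Lipschitz along the flow generated by $Q_1$, so $\|Q_1\Phi\|\leq\alpha^C$ by \eqref{eq:moments}. Up to negligible terms, we conclude that $\langle\Phi,Q_1\Phi\rangle\geq2\kappa\|\Phi\|^2$ and, by Lemma~\ref{lemma:velocity},
\[
\dot X_1[\Phi]\geq\Big(\frac{2\kappa}M-\frac{Cu}L\Big)\|\Phi\|^2\geq\frac\kappa M\|\Phi\|^2 .
\]
We may thus take $\sigma=1$ and $w=\kappa/M$ in \eqref{eq:dF}. Since $wT=L^{17/2}/m$, this proves \eqref{eq:min}.
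\end{proof}

We divide $\R$ into the intervals $I_j=[jL^{10},(j+1)L^{10})$, $j\in\mathbb Z$. During the time $T$ the electron sees only the hard phonons in nearby intervals.

\begin{lemma}\label{lemma:decouple}
Let $z\in I_j$ and $I=\bigcup_{|i-j|\leq3}I_i$. For every cutoff $g$ and $|t|\leq T$,
\begin{equation}
U_tg\,\one_z\approx e^{-iH_It}g(B_I/\eps)\,\one_z .
\end{equation}
\end{lemma}

\begin{proof}
Suppose that $\|\Phi\|+\|B\Phi\|\leq C$ and $\one(|x_1-z|\geq L^{10})\Phi\approx0$. We first show that
\begin{equation}\label{eq:local}
B_I^{-1}B\Phi\approx\Phi .
\end{equation}
Let $0\leq\zeta(x_1)\leq1$ be $1$-Lipschitz, with $\zeta=0$ for $|x_1-z|\leq L^{10}$ and $\zeta=1$ for $|x_1-z|\geq2L^{10}$. By \eqref{eq:IMS}, $\|\zeta\Phi\|_+$ is negligible. On the support of $1-\zeta$, the kernel of $H-H_I$ vanishes unless $\varrho\geq L^{10}$. Hence \eqref{eq:major} gives
\[
|\langle\Phi',(H-H_I)\Phi\rangle|\leq C\|\Phi'\|_+\big(\|\zeta\Phi\|_++e^{-L}\|\Phi\|_+\big)
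\]
for all $\Phi'$, which implies \eqref{eq:local}.

Let $\Psi$ be normalized. By Lemma~\ref{lemma:tails} we may take $\Phi=\eps B^{-1}e^{ir\eps/B}\one_z\Psi$ for $|r|\leq L/4$. Thus $(B_I^{-1}-B^{-1})e^{ir\eps/B}\one_z\approx0$. Duhamel's formula and \eqref{eq:gR} give the claim for $t=0$.

By \eqref{eq:max} we may also take $\Phi=\Psi_t$ and $\Phi=B\Psi_t$, where $\Psi_t=e^{-iBt}g\one_z\Psi$. Hence $\Upsilon_t=B_I^{-1}B\Psi_t$ satisfies $\Upsilon_t\approx\Psi_t$ and $i\partial_t\Upsilon_t\approx B\Psi_t=B_I\Upsilon_t$. It follows that $\Psi_t\approx e^{-iB_It}\Psi_0$.
\end{proof}

We now iterate. To avoid an amplification of errors, we first project onto the range of $S$ before every step. The projections will be removed afterwards.

\begin{lemma}\label{lemma:iterate}
Let $0\leq g\leq1$ be a cutoff, $T/2\leq t\leq T$ and $\M=U_tgS$. Then $\M^N$ almost conserves each $Q_i$, uniformly in $1\leq N\leq e^{L^{1/4}}$.
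\end{lemma}

\begin{proof}
The assumptions are symmetric under permutations of the axes, so it suffices to consider $Q_2$.

\textbf{Step 1}: We replace $\M$ by an operator with exact support properties. Let $\chi_i$ be the piecewise linear hat functions supported in the closure of $I_{i-1}\cup I_i$, with $\sum_i\chi_i=1$. Set $Y_i=Y(\chi_i)$ and $\Lambda_i=\Lambda(I_i)$. The \emph{label} of a configuration consists of the integers
\[
z=\lfloor x_1\rfloor,\qquad\lambda_i=\lfloor\Lambda_i\rfloor,\qquad\eta_i=\lfloor Y_i\rfloor\bmod\Xi\qquad(i\in\mathbb Z).
\]
Only finitely many of them are non-zero, so there are countably many labels.

A \emph{bin} $\beta$ is specified by an integer $0\leq z\leq e^{L^{1/3}}$, say $z\in I_j$, by values $\lambda_i\leq\bar n$ for $|i-j|\leq3$, and by values $\eta_i$ for $|i-j|\leq4$. Let $\one_\beta$ be the corresponding projection. Let $I$ be as in Lemma~\ref{lemma:decouple}, and define $A$ as in Lemma~\ref{lemma:passage} from these data, with
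\begin{equation}\label{eq:n}
n=n_0+\sum_{|i-j|\leq3}\lambda_i .
\end{equation}
Then $A\leq1$ on the bin. We set
\[
\M'=\sum_\beta\one(z+L^8<x_1<z+L^{10})\,\one(A<L)\,e^{-iH_It}g(B_I/\eps)\,S\,\one_\beta .
\]
There are at most $\alpha^Ce^{L^{1/3}}$ bins, and $S$ commutes with $\one_\beta$ and $\Sigma$. Lemmas~\ref{lemma:tails}, \ref{lemma:passage}, \ref{lemma:motion} and~\ref{lemma:decouple} show that $\M'\approx\M\,\one(0\leq\lfloor x_1\rfloor\leq e^{L^{1/3}})$. In particular $\|\M'\|$ exceeds $1$ by at most a negligible amount. Starting from $z=0$, the first $N$ iterates of $\M'$ keep $z$ in the allowed range. Telescoping and Lemma~\ref{lemma:tails} therefore give
\begin{equation}\label{eq:MM}
\M^N\one_0\approx\Sigma\,\M'^N\,\Sigma\,\one_0 .
\end{equation}

The operator $\M'$ commutes with $P_2$. It connects a label with $z\in I_j$ only to labels obeying the following rules, with $n$ given by \eqref{eq:n}:
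\begin{itemize}
\item[(i)] $z$ increases by at least $L^8-1$;
\item[(ii)] for $|i-j|\leq4$, $\lambda_i$ changes by at most $2\nu(n)$, and $\eta_i$ by at most $2\rho(n)$ modulo $\Xi$;
\item[(iii)] for $|i-j|\geq5$, $\lambda_i$ and $\eta_i$ do not change.
\end{itemize}
Here we use that $H_I$ and $S$ commute with all functions of the phonons with $|k_2|>K$ and $y_1\notin I$. For $|i-j|\geq5$, the electron contributes to $Y_i$ neither before nor after the step.

\textbf{Step 2}: We bound the change of $Y$ along any sequence of $N+1$ labels that obeys (i)--(iii) and whose first and last members occur in the range of $\Sigma$. By (i), each index $i$ satisfies $|i-j|\leq4$ in at most $CL^2$ steps.

Let $\lambda_i^0$ be the initial value of $\lambda_i$, and $\lambda_i^*$ its maximum along the sequence. By (ii) and (iii),
\[
\lambda_i^*\leq\lambda_i^0+\frac CL\Big(n_0+\sum_{|i'-i|\leq7}\lambda_{i'}^*\Big).
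\]
The sequence $\lambda^*$ is bounded, so we can iterate this inequality. We find $\lambda^*\leq n_0+\mathsf k*\lambda^0$ for a sequence $\mathsf k\geq0$ with $\sum_i\mathsf k_i\leq2$. Note that $\sum_i\lambda_i^0\leq\bar n$.

On the range of $\Sigma$, at most $2(\bar n+1)$ of the $Y_i$ are non-zero. So there $Y=\sum_i\eta_i+O(\bar n)$ modulo $\Xi$. Moreover, the set $\mathcal I$ of indices for which the initial or the final value of $\eta_i$ is non-zero has at most $C\bar n$ elements. The other indices do not contribute to the change of $\sum_i\eta_i$, whatever happens in between. Modulo $\Xi$, the change of $Y$ is thus at most
\[
C\bar n+CL^2\sum_{i\in\mathcal I}L^{11}K^{1/2}\Big(n_0+\sum_{|i'-i|\leq7}\lambda_{i'}^*\Big)\leq CL^{13}K^{1/2}n_0\bar n=CL^{26}K\bar n=CL^{-9}\pp .
\]
This bound does not depend on $N$. By \eqref{eq:principle} and \eqref{eq:MM}, $\M^N\one_0$ almost conserves $Q_2$.

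\textbf{Step 3}: It remains to remove $\one_0$. Let $\mathcal O=\one(\dist(Q_2,\mathcal J)>\kappa_0)\,\M^N\,\one(Q_2\in\mathcal J)$, so that $\mathcal O\one_0\approx0$. Since $\|[x_1,U_tg]\|\leq C(T+L^6)$, we have $\|[x_1,\mathcal O]\|\leq N\alpha^C$.

The contraction $\mathcal O$ commutes with $P_1$, and $x_1=i\partial/\partial P_1$ in the corresponding fiber decomposition. The fibers $\mathcal O(P_1)$ are therefore Lipschitz with constant $N\alpha^C$. Testing $\mathcal O$ on $e^{irx_1}\one_0$ times a fixed vector in the fiber gives $\|\mathcal O(r)\|^3\leq CN\alpha^C\|\mathcal O\one_0\|^2$ for every $r\in\R$. Hence $\mathcal O\approx0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Choose cutoffs $0\leq g,g_1\leq1$ with $g_1\Pi=\Pi$ and $gg_1=g_1$. Complex conjugation reverses $t$ and $Q$, so we may assume $t>0$. Let $N=\lceil t/T\rceil$, which is at most $e^{L^{1/4}}$, and set $\mathcal U=U_tg^N=(U_{t/N}g)^N$.

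Let $|Q^0|\geq9\kappa$ and $S_0=\one(|Q-Q^0|\leq\kappa_0)$. We claim that
\begin{equation}\label{eq:band}
\one(|Q-Q^0|>4\kappa_0)\,\mathcal U\,S_0\approx0 .
\end{equation}
For $N=1$ this follows from Lemma~\ref{lemma:short}. Otherwise Lemma~\ref{lemma:iterate} applies to $\M=U_{t/N}gS$, and shows that $(1-S)\M^lS_0\approx0$ for $0\leq l\leq N$. Hence
\[
(\mathcal U-\M^N)S_0=\sum_{l=0}^{N-1}(U_{t/N}g)^{N-l}(1-S)\M^lS_0\approx0,
\]
and \eqref{eq:band} follows from Lemma~\ref{lemma:iterate}. By complex conjugation it also holds for $\mathcal U^*$.

Divide $\R^3$ into cubes of side $\kappa_0$. For $\xi\in\R^3$, let $[\xi]$ be the center of the cube containing $\xi$ if this center has modulus at least $9\kappa$, and let $[\xi]=0$ otherwise. Set $Q^\flat=[Q]\Sigma$. By \eqref{eq:tails}, \eqref{eq:moments} and the Cauchy--Schwarz inequality, $Q(1-\Sigma)g\approx0$. Hence $\|(Q-Q^\flat)g\|\leq C\kappa$.

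We write $[Q^\flat,\Sigma\mathcal U\Sigma]$ as a block matrix with respect to the polynomially many relevant cubes. The blocks between two cubes on which $[\,\cdot\,]=0$ vanish. By \eqref{eq:band} for $\mathcal U$ and $\mathcal U^*$, the other blocks are negligible unless the two centers are within $5\kappa_0$ of each other. This leaves a bounded number of diagonals, each of norm at most $10\kappa$. Therefore $\|[Q^\flat,\mathcal U]\|\leq C\kappa$. The same argument, with Lemma~\ref{lemma:short} at $t=0$, gives
\begin{equation}\label{eq:Qg}
\|[Q,\tilde g]\|\leq C\kappa\qquad\text{for every cutoff }\tilde g .
\end{equation}
Up to errors of norm $C\kappa$ we now have
\[
QU_t\Pi=Q^\flat\mathcal U\Pi=\mathcal UQ\Pi=\mathcal Ug_1Q\Pi=U_tg_1Q\Pi=U_tQ\Pi .
\]
Since $\kappa/M=\eps^{1/480}u/m$, we obtain
\begin{equation}\label{eq:vcons}
\|(v(t)-v)\Pi\|\leq C\eps^{1/480}u,
\end{equation}
which proves \eqref{eq:main1} for large $\alpha$.

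For \eqref{eq:main2} we apply Lemma~\ref{lemma:velocity} to $\vartheta(d+1/2)g\Psi$. By \eqref{eq:IMS}, \eqref{eq:tails} and \eqref{eq:moments}, this gives $\|g(\dot X-v)g\|\leq Cu/L$. We have
\[
(X(t)-X)g_1=\int_0^tdr\,U_r^*\,g\dot Xg\,U_rg_1+\big(U_t^*[X,g]U_t-[X,g]\big)g_1 .
\]
The last term has norm at most $CL^6$ by \eqref{eq:tails}. We multiply by $\Pi$ on the right. By \eqref{eq:Qg} and \eqref{eq:vcons}, the integrand then equals $v\Pi$ up to $C\eps^{1/480}u$. Since $|X-x|\leq3L^5$ and $L^6=\eps^{-1/40}$, the bound \eqref{eq:main2} follows.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:pekar}]
We apply Theorem~\ref{thm:main} at the energy $\eps'=\eps^{1-\gamma}\leq\alpha^{-\delta/2}$. In this proof $\Pi$, $Q$, $v$, $K$, $L$ and $\kappa$ refer to $\eps'$, while $u$ refers to $\eps$. The time interval of the Corollary is admissible. Since $\eps'^{\,1/2+\gamma}=o(\eps^{1/2})$, the velocity error in \eqref{eq:main2} and $\kappa/M$ are both $o(u)$.

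Let $\Psi=\psi_0\otimes W(\alpha^2\varphi_0)\Omega$. By \eqref{eq:classical} below, $\|\varphi_0-\phiP^z\|_2\leq C\eps^{1/2}$, and $\psi_0$ is within $o(1)$ of $\psiP^z$ up to a phase. The mean of $v$ in $\Psi$ is
\[
\tfrac\hbar m\langle\varphi_0,k\one(|k|\leq K)\varphi_0\rangle=V+O(\hbar K\eps)=V+o(u).
\]
Its standard deviation is $\hbar^{3/2}m^{-1}\|k\one(|k|\leq K)\varphi_0\|_2\leq C\alpha^{-3}=o(u)$.

Let $0\leq g\leq1$ be a cutoff that equals $1$ for $H\leq\eP+\eps'/2$ and satisfies $g=\Pi g$. Set $\Psi'=g\,\one(|x-z|\leq\eps^{-1/30})\Psi$. Since $\langle\Psi,H\Psi\rangle\leq\eP+\eps$ and $H\geq\eP-C\hbar$, we have $\|(1-g)\Psi\|^2\leq C\eps/\eps'$. Hence $\|\Psi-\Psi'\|\to0$.

By \eqref{eq:tails} and \eqref{eq:Qg}, $\|(x-z)\Psi'\|\leq C\eps^{-1/30}$ and $\|(v-V)\Psi'\|=o(u)$. Thus \eqref{eq:main2} gives
\[
\|(x-z-Vt)e^{-iHt}\Psi'\|\leq C\eps^{-1/30}+o(u)|t|,
\]
and Chebyshev's inequality completes the proof.
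\end{proof}

\appendix

\section{Appendix: Proof of Lemma \ref{lemma:coercive}}

The lower bound on $H$ in Lemma~\ref{lemma:coercive} is known, even with the sharp constant \cite{BS1}. We need the additional positive terms, and give a direct proof. From \cite[Lemma~2.6 and the proof of Lemma~2.7]{FRS} we take the inequality
\begin{equation}\label{eq:classical}
\Gfun(\psi,\varphi)-\eP\geq c\inf_{z,\theta}\big(\|\psi-e^{i\theta}\psiP^z\|_{H^1}^2+\|\varphi-\phiP^z\|_2^2\big),\qquad\|\psi\|_2=1,
\end{equation}
and from \cite[Lemma~2.2]{FRS} the bound $\|V_\varphi\psi\|_2\leq C\|\varphi\|_2\|\psi\|_{H^1}$.

\begin{proof}[Proof of Lemma \ref{lemma:coercive}]
We use two elementary facts. First, $\langle q,f\rangle^2\leq a^*(f)a(f)+\hbar/2$ for real normalized $f$. Hence
\begin{equation}\label{eq:qq}
\langle q,\mathcal Tq\rangle\leq\|\mathcal T\|\,\N+\tfrac\hbar2\tr\mathcal T
\end{equation}
for real trace class operators $\mathcal T\geq0$. Second, for any ball $\mathcal B$,
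\begin{equation}\label{eq:split}
\phi(G_x)=V_{\one_{\mathcal B}\tilde q}(x)+\phi(\Gamma\one_{\mathcal B^c}G_x)+\phi((1-\Gamma)G_x).
\end{equation}
By \eqref{eq:LY}, the last term is form bounded by $CL^{-3}\|\cdot\|_+^2$. The same holds for the middle term where $\dist(x,\mathcal B^c)\geq L^6/4$, since there $\|\one_{\mathcal B^c}G_x\|_2\leq CL^{-3}$. For arbitrary $x$ we have $\|\Gamma\one_{\mathcal B^c}G_x\|_2\leq CL^9$.

\textbf{Step 1}: We show that
\begin{equation}\label{eq:rough}
\|\Psi\|_+^2\leq CL^2\langle\Psi,(H-\eP)\Psi\rangle\qquad\text{if $\Psi$ is supported in }\{d\geq1/8\}.
\end{equation}
After an IMS localization in $x$, with error $CL^{-10}$, we may assume $|x-x_0|\leq L^5$ for some $x_0$. Let $\mathcal B$ be the ball of radius $2L^6$ around $x_0$. We use \eqref{eq:split}, and \eqref{eq:qq} with $\mathcal T=\Gamma\one_{\mathcal B}\Gamma$, whose trace is $CL^{36}$. With $\psi_q=\Psi(\cdot,q)/\|\Psi(\cdot,q)\|_2$ and $\mathbb E$ the Gaussian expectation, this gives
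\[
\langle\Psi,H\Psi\rangle+CL^{-3}\|\Psi\|_+^2\geq\mathbb E\big[\Gfun(\psi_q,\one_{\mathcal B}\tilde q)\,\|\Psi(\cdot,q)\|_2^2\big].
\]
Suppose that $\Gfun(\psi_q,\one_{\mathcal B}\tilde q)<\eP+cL^{-2}$ with $c$ small. By \eqref{eq:classical} there is a $z$ such that $\|\one_{\mathcal B}\tilde q-\phiP^z\|_2\leq1/(16L)$ and $\psi_q$ does not vanish identically on $|x-z|\leq1$. Then $|z-x_0|\leq L^5+1$, and $d\leq1/16$ for $|x-z|\leq1$. This contradicts the assumption on the support. Hence the right side is at least $(\eP+cL^{-2})\|\Psi\|^2$. Together with $\|\Psi\|_+^2\leq C\langle\Psi,(H-\eP+C)\Psi\rangle$, this proves \eqref{eq:rough}.

\textbf{Step 2}: Let $\Psi$ be supported in $\{d\leq1,\ |X-z|\leq\hbar^{1/2}\}$. By translation we may take $z=0$. Let $b=a-\phiP$ and $\eta=q-\phiP$, and define $\N_b$ and $\phi_b$ with $b$ in place of $a$. Let $\mathcal B$ be the ball of radius $L^6/2$ around $0$, and let $f_i=\Gamma\partial_i\varphi_L$. By the construction of $X$ and radial symmetry, on the support of $\Psi$ we have
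\begin{equation}\label{eq:support}
|x|\leq2L^5,\qquad\|\one_{\mathcal B}\Gamma\eta\|_2\leq C/L,\qquad|\langle\eta,f_i\rangle|\leq C\hbar^{1/2}.
\end{equation}

Let $\mathsf h=h_{\phiP}-\inf\mathrm{spec}\,h_{\phiP}$. Then
\[
H-\eP=\mathsf h+\N_b+\mathsf V,\qquad\mathsf V=\phi_b(G_x+\phiP).
\]
We write $\Psi=\Psi_0+\Psi_1$, where $\Psi_0=|\psiP\rangle\langle\psiP|\Psi$. The last two bounds in \eqref{eq:support} involve only $q$, so they hold on the supports of both $\Psi_0$ and $\Psi_1$. We have $\langle\Psi_0,\mathsf V\Psi_0\rangle=0$. The spectral gap of $\mathsf h$ gives $\langle\Psi_1,\mathsf h\Psi_1\rangle\geq c\|\langle p\rangle\Psi_1\|^2$.

We split $\mathsf V$ as in \eqref{eq:split}, with $G_x+\phiP$ in place of $G_x$ and $\eta$ in place of $q$. For $|x|>2L^5$ the function $\Psi_1=-\Psi_0$ is exponentially small. With \eqref{eq:support} we obtain
\begin{equation}\label{eq:V11}
|\langle\Psi_1,\mathsf V\Psi_1\rangle|\leq\frac CL\big(\|\langle p\rangle\Psi_1\|^2+\|b\Psi\|^2\big)+\hbar\|\Psi\|^2 .
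\end{equation}

Let $R$ be the inverse of $\mathsf h$ on $\{\psiP\}^\perp$, extended by zero. Define $\mathcal K\geq0$ on real functions by $\langle f,\mathcal Kf\rangle=\|R^{1/2}V_f\psiP\|_2^2$. Its trace $4\int dk\,|k|^{-2}\|R^{1/2}e^{ik\cdot x}\psiP\|_2^2$ is finite. For $0<\lambda<1$,
\begin{equation}\label{eq:V10}
2|\langle\Psi_1,\mathsf V\Psi_0\rangle|\leq(1-\lambda)\langle\Psi_1,\mathsf h\Psi_1\rangle+(1-\lambda)^{-1}\big\langle\Psi_0,\langle\eta,\mathcal K\eta\rangle\Psi_0\big\rangle .
\end{equation}
By perturbation theory, $1-\mathcal K$ is the quadratic part of $\varphi\mapsto\inf_\psi\Gfun(\psi,\varphi)$ at $\phiP$ in real directions. It vanishes on the functions $\partial_i\phiP$. By \eqref{eq:classical} it is bounded below by a positive constant on their orthogonal complement. Since $\|f_i-\partial_i\phiP\|_2\leq C/L$, for a small fixed $\lambda$ we have
\[
(1-\lambda)^{-1}\mathcal K\leq\mathcal K'+C\sum_{i=1}^3|f_i\rangle\langle f_i|,\qquad0\leq\mathcal K'\leq1-c,\qquad\tr\mathcal K'\leq C .
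\]
By \eqref{eq:qq} and \eqref{eq:support}, the last term in \eqref{eq:V10} is at most $(1-c)\|b\Psi_0\|^2+C\hbar\|\Psi\|^2$. In combination with \eqref{eq:V11}, this yields
\begin{equation}\label{eq:fine}
\|\langle p\rangle\Psi_1\|^2+\|b\Psi\|^2\leq C\langle\Psi,(H-\eP+C\hbar)\Psi\rangle .
\end{equation}

The right side of \eqref{eq:fine} also bounds $\langle\Psi,\N_>\Psi\rangle$ and $|\langle\Psi,a((1-\Gamma)G_x)\Psi\rangle|$. Indeed, $\|(1-\Gamma)\phiP\|_{H^2}\leq\hbar$, so in both terms we may replace $a$ by $b$. In the second term, the part between $\Psi_0$ and $\Psi_0$ is the expectation of $-b((1-\Gamma)\phiP)$. The mixed parts are controlled by \eqref{eq:FS}, applied to the product state $\Psi_0$. The remaining part is controlled by \eqref{eq:LY}.

\textbf{Step 3}: Let $\Psi$ be supported in $\{d\leq1\}$. Choose a real smooth $j$ supported in the unit ball with $\|j\|_2=1$, and let $j_z=\hbar^{-3/4}j(\hbar^{-1/2}(X-z))$. Then $\int dz\,j_z^2=1$. On $\{d\leq1\}$ we have $\int dz\,|\nabla j_z|^2\leq C\hbar$, by \eqref{eq:Xglobal} and \eqref{eq:gradX}. Moreover,
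\[
j_z(a-\phiP^X)\Psi=(a-\phiP^z)j_z\Psi-\tfrac\hbar2(\nabla_qj_z)\Psi+(\phiP^z-\phiP^X)j_z\Psi .
\]
The operators $\N_>$ and $a((1-\Gamma)G_x)$ commute with functions of $x$ and $\tilde q$. We apply Step 2 to $j_z\Psi$, integrate over $z$ and use \eqref{eq:IMS}. The result is
\begin{multline}\label{eq:good}
\|(a-\phiP^X)\Psi\|^2+\langle\Psi,\N_>\Psi\rangle+|\langle\Psi,a((1-\Gamma)G_x)\Psi\rangle|\\
\leq C\langle\Psi,(H-\eP+C\hbar)\Psi\rangle .
\end{multline}
This contains \eqref{eq:coer2}.

\textbf{Step 4}: For general $\Psi$ we localize with $\cos\beta$ and $\sin\beta$, where $\beta=\frac\pi2\min\{1,(8d-1)_+\}^n$ and $n=n(\delta)$ is so large that $L^{-2n}\leq\hbar$. Distinguishing the cases $\beta\geq L^{-n}$ and $\beta<L^{-n}$, we bound the IMS error by
\[
|\nabla\beta|^2\leq CL^{-10}\beta^{2-2/n}\leq CL^{-8}\sin^2\beta+\hbar .
\]
We apply \eqref{eq:good} to $(\cos\beta)\Psi$ and \eqref{eq:rough} to $(\sin\beta)\Psi$. The latter absorbs the term $CL^{-8}\sin^2\beta$. This gives $H\geq\eP-C\hbar$. Since $\sin\beta=1$ on $\{d\geq1/4\}$, and since both terms in the second line of \eqref{eq:coer1} are bounded by $C\|\cdot\|_+^2$, it also gives \eqref{eq:coer1}.
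\end{proof}

\end{document}
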